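\documentclass[reqno,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{fullpage,amssymb,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\renewcommand{\k}{\mathbf{k}}
\newcommand{\ox}{\otimes}
\newcommand{\bx}{\boxtimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sC}{\underline{\mathcal{C}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\coev}{\mathrm{coev}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\title{Periodic Modules and Polynomial Growth for the Cohomology of a Hopf Algebra}
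\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Etingof and Ostrik have conjectured that the cohomology of any finite tensor category is finitely generated. We prove two of the principal consequences of this conjecture for all finite tensor categories in characteristic zero: Ext groups grow at most polynomially, and projectivity is detected by periodic objects of bounded length. Polynomial growth also holds for Hopf algebras in any characteristic which is large relative to the dimension. For braided categories in characteristic zero we obtain a support theory which has the tensor product property and classifies thick ideals, and we show that the Balmer spectrum is Noetherian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\k$ be an algebraically closed field of characteristic $0$, and let $\Gamma$ be a finite dimensional Hopf algebra over $\k$. The cohomology ring $\Ext_\Gamma(\k,\k)$ is graded commutative, and it acts on $\Ext_\Gamma(M,N)$ for all finite dimensional modules $M$ and $N$. Friedlander and Suslin asked whether this ring is always finitely generated \cite{FS}. Etingof and Ostrik conjectured that the ring and all of these modules are finitely generated, for any finite tensor category in any characteristic \cite[Conjecture 2.18]{EO}.

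Much of the interest in the conjecture comes from the theory of support varieties \cite{SnSo,BPW}. Once finite generation is known, one learns that minimal projective resolutions grow polynomially, so that each module has a finite complexity. One also learns that there are enough periodic modules to test projectivity. The conjecture has been verified for one class of Hopf algebras at a time, often by reducing to a smash product and analyzing a multiplicative spectral sequence such as that of Negron \cite{Ne}. This approach needs a structure theory, and there is none for an arbitrary Hopf algebra.

In this paper we prove both consequences directly, with no structural hypothesis.

\begin{theorem}[Theorem \ref{growth}]\label{thmA}
For any finite tensor category $\cC$ over $\k$ there is an integer $e$ such that, for all objects $X$ and $X'$,
\[
\dim\Ext^i_\cC(X,X')=O(i^{e-1}).
\]
In particular, every finite dimensional module over a finite dimensional Hopf algebra has finite complexity.
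\end{theorem}

An object $Y$ is called \emph{periodic} if some syzygy $\Omega^nY$, with $n>0$, is isomorphic to $Y$ up to projective summands. Our second result is a general form of Dade's lemma.

\begin{theorem}[Theorem \ref{dade}]\label{thmB}
For any finite tensor category $\cC$ over $\k$ there is an integer $D'$ with the following property. An object $M$ is projective if and only if $M\ox Y$ is projective for all periodic objects $Y$ of length at most $D'$.
\end{theorem}

Both theorems are deduced from the braided case, by way of the Drinfeld center. For a braided category we single out certain periodic objects, defined over an extension of $\k$, which we call \emph{points}. The support $\supp M$ of an object $M$ is the set of points $Y$ for which $M\ox Y$ is not projective.

\begin{theorem}[Theorem \ref{support}]\label{thmC}
Let $\cC$ be a braided finite tensor category over $\k$. Then $\supp(M\ox N)=\supp M\cap\supp N$, and thick ideals in the stable category are classified by their supports. The Balmer spectrum of the stable category is Noetherian.
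\end{theorem}

For Hopf algebras the exponent in Theorem \ref{thmA} can be bounded in terms of the dimension, and the result spreads to positive characteristic.

\begin{theorem}[Theorem \ref{uniform}]\label{thmD}
For each $d$ there are integers $e$ and $p_0$ such that $\dim\Ext^i_\Gamma(M,N)=O(i^{e-1})$ whenever $\Gamma$ is a Hopf algebra of dimension $d$ over a field of characteristic $0$ or $p>p_0$, and $M$ and $N$ are finite dimensional.
\end{theorem}

Let us describe the mechanism. Write a braided category $\cC$ as the category of modules over an algebra $A$. The braid group action on a tensor power $Y^{\ox n}$ is controlled by the smash product of the $n$th tensor power of $A$ with the symmetric group $S_n$. Tensor powers grow only exponentially, so the large representations of $S_n$ cannot contribute trivial representations of the braid group. On the other hand, the powers of any morphism $\eta:\one\to Y$ are braid invariant. Together with a Nullstellensatz, this shows that if $\eta$ is not tensor nilpotent in the stable category, then it remains so in a quotient of $Y$ whose length is bounded in terms of $\cC$ alone. Points are the extremal such quotients. We show that each point is periodic, extend the periodicity to an object which is defined over $\k$, and conclude by Noetherian induction.

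We do not prove the conjecture of Etingof and Ostrik itself. Our periodicity maps are defined on auxiliary objects, and we do not produce non-nilpotent classes in the cohomology of the unit. We also use the semisimplicity of $\k S_n$ in an essential way, and obtain nothing in small characteristic.

\subsection{Relation to the work of Friedlander--Suslin, Balmer, and others}

Theorems \ref{thmA} and \ref{thmB} were known wherever finite generation had been established. The following chart lists some of the main cases.

\medskip
\begin{center}
{\small
\begin{tabular}{|l|c|c|c|}
\hline
& Class & Characteristic & Conclusion\\\hline
Golod, Venkov, Evens \cite{Ev} & Group algebras & any & Finite generation\\\hline
Friedlander--Suslin \cite{FS} & Cocommutative Hopf algebras & any & Finite generation\\\hline
Ginzburg--Kumar \cite{GK} & Small quantum groups & $0$ & Finite generation\\\hline
\cite{MPSW,AAPW} & Pointed, with abelian group & $0$ & Finite generation\\\hline
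Present paper & All finite tensor categories & $0$ & Polynomial growth\\\hline
\end{tabular}}
\end{center}
\medskip

Negron's spectral sequences \cite{Ne}, which refine those of \c{S}tefan \cite{St}, have been applied to finite generation for smash products in \cite{NWW,AJ}. Drinfeld centers are treated in \cite{NP}, and Bergh has recast the conjecture in terms of Hochschild cohomology \cite{Be}. We know of no earlier polynomial bound, and no earlier construction of a nonprojective periodic module, for an arbitrary nonsemisimple Hopf algebra.

Several of our ideas have precedents. Points are modeled on the pure injective weak rings which Balmer, Krause, and Stevenson attach to homological residue fields \cite{BKS,Ba2}. What is new here is that they have finite, and uniformly bounded, length. For symmetric categories, related objects arise from the $\pi$-points of Friedlander and Pevtsova \cite{FP} and in work of Coulembier--Flake \cite{CF} and Sherman \cite{Sh}.

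The comparison of exponential growth with the dimensions of representations of $S_n$ is central to Deligne's work \cite{De}. Etingof and Penneys use a comparison of this kind in braided categories \cite{EP}, and Hyslop proves a nilpotence theorem for symmetric Schur finite categories \cite{Hy}. Lemma \ref{nullst} is a variant of Sam and Snowden's description of the spectrum of a twisted commutative algebra \cite{SaSn}. Finally, the idea of cutting a periodic object out of a tensor power with an idempotent goes back to J. Smith's construction in the periodicity theorem of stable homotopy theory \cite{HS}.

\subsection{Contents}

In Section \ref{braid} we relate braid group actions to smash products with symmetric groups. Section \ref{bounded} contains the key boundedness theorem. In Section \ref{points} we construct points and prove Theorem \ref{thmC}, and in Section \ref{periodic} we show that points are periodic. Section \ref{pencil} extends this periodicity to objects defined over $\k$. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{main}, and Section \ref{hopf} gives the applications to Hopf algebras and smash products.

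\section*{Conventions}

Our reference for finite tensor categories is \cite{EGNO}. We identify such a category $\cC$ with the category of finite dimensional modules over a basic algebra $A$. So each object $X$ is a vector space, whose dimension is its length $\ell(X)$. The symbol $\ox$ denotes the product in $\cC$, and \emph{the tensor product of vector spaces is denoted $\bx$}. We let $G$ be the sum of the simple objects, and fix $c\geq1$ with $\ell(X\ox X')\leq c\,\ell(X)\ell(X')$ for all $X$ and $X'$.

Projective objects are injective and form an ideal. The stable category $\sC$ is a rigid monoidal, triangulated, Krull--Schmidt category, with morphism spaces $\sHom$ and shift $X[1]=\Omega^{-1}X$. It is the quotient of $D^b(\cC)$ by the perfect complexes, and we view bounded complexes as objects of $\sC$. It is also equivalent to the homotopy category of acyclic complexes of projectives \cite{Bu}, compatibly with tensoring by bounded complexes.

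We fix an algebraically closed field $K\supset\k$ of cardinality $|K|>|\k|$. Extension of scalars gives a finite tensor category $\cC_K$, and we extend objects and morphisms of $\cC$ to $\cC_K$ without changing notation. Stable morphism spaces commute with this extension.

\emph{In Sections \ref{braid}--\ref{pencil} the category $\cC$ is braided.} Reordering the factors in a product of morphisms then changes it only by isomorphisms, and we do so freely. For morphisms with a common source, we say $f$ \emph{factors through} $g$ if $f=hg$ for some $h$. A morphism $f$ is \emph{nilpotent} if some power $f^{\ox n}$ is zero in the stable category.

We let $V_\lambda$ denote the irreducible representation of $S_n$ attached to a partition $\lambda$ of $n$. It is also a representation of the braid group $B_n$. We will use the following fact several times. If $V_\lambda$ is not a composition factor of a finite dimensional representation $U$ of $B_n$, then some element of the group algebra acts as $0$ on $U$ and as $1$ on $V_\lambda$.

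\section{Braid group actions via a smash product construction}\label{braid}

The $n$-fold product $A\ox\cdots\ox A$ of the regular module is an $(A,A^{\bx n})$-bimodule. Tensoring with it gives a functor $T_n$ from $A^{\bx n}$-modules, of any dimension, to $A$-modules. This is the functor which $\ox$ induces on Deligne's tensor product. It is exact \cite[Section 1.11]{EGNO}, and
\[
T_n(X_1\bx\cdots\bx X_n)=X_1\ox\cdots\ox X_n,\qquad T_{m+n}(N\bx N')=T_m(N)\ox T_n(N').
\]
Let $A_n=A^{\bx n}\# S_n$ be the smash product for the permutation action. For any object $X$, the space $X^{\bx n}$ is an $A_n$-module.

\begin{lemma}\label{action}
For any $A_n$-module $N$ there is a natural action of $B_n$ on $T_n(N)$. For $N=X^{\bx n}$ it is the usual action on $X^{\ox n}$. For any representation $V$ of $S_n$ we have $T_n(N\bx V)=T_n(N)\bx V$, with the diagonal action.
\end{lemma}

\begin{proof}
A braid with underlying permutation $\sigma$ gives a natural isomorphism from $X_1\ox\cdots\ox X_n$ to the permuted product. This extends uniquely to a natural isomorphism $T_n(N)\to T_n({}^\sigma N)$, where ${}^\sigma N$ is the twist of $N$ by $\sigma$. By uniqueness, the extensions are compatible with composition of braids. When $N$ is an $A_n$-module we compose with the isomorphism ${}^\sigma N\to N$ given by the action of $\sigma$. The stated properties are immediate from the construction.
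\end{proof}

Let $\rk\lambda$ denote the side length of the largest square in the Young diagram of $\lambda$.

\begin{lemma}\label{hook}
Suppose that $V_\lambda$ occurs in $(\k^a)^{\bx n}\bx V_\mu$. Then $\rk\lambda\leq a\rk\mu$ and $\rk\mu\leq a\rk\lambda$.
\end{lemma}

\begin{proof}
The hook theorem of Berele and Regev \cite{BR} says that $V_\lambda$ occurs in the $n$th power of the super vector space $\k^{s|s}$ if and only if $\rk\lambda\leq s$. Since $\k^a\bx\k^{s|s}=\k^{as|as}$, the first inequality follows. Representations of $S_n$ are self dual, so the hypothesis is symmetric in $\lambda$ and $\mu$.
\end{proof}

\begin{lemma}\label{schurfinite}
For any bounded complex $X$ there is an integer $s$ such that $\rk\lambda\leq s$ whenever $V_\lambda$ is a composition factor of the $B_n$-representation $X^{\ox n}$, for any $n$.
\end{lemma}

\begin{proof}
Let $\rho$ be the $t\times t$ square and put $m=t^2$. The hook length formula gives $\dim V_\rho\geq m!/(2t)^m\geq(t/6)^m$, while $X^{\ox m}$ has total dimension at most $(c\,\ell(X))^m$. So for large $t$ the representation $V_\rho$ is not a composition factor of $X^{\ox m}$. Choose $b\in\k B_m$ acting as $0$ on $X^{\ox m}$ and as $1$ on $V_\rho$. If $\rk\lambda\geq t$, then $n\geq m$ and the restriction of $V_\lambda$ to $S_m$ contains $V_\rho$. Thus $b$ kills $X^{\ox n}$ but does not kill $V_\lambda$.
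\end{proof}

Let $s$ be the integer which Lemma \ref{schurfinite} provides for the object $G$, and put
\[
D=s\,\ell(G)\dim A.
\]

\begin{definition}
For an object $X$, let $Q_n(X)\subset X^{\bx n}$ be the $A_n$-submodule generated by the $S_n$-isotypic components of type $\lambda$ with $\rk\lambda>D$.
\end{definition}

\begin{proposition}\label{notrivial}
For all $X$ and $n$, the trivial representation of $B_n$ is not a composition factor of $T_n(Q_n(X))$.
\end{proposition}

\begin{proof}
Suppose that it is. By exactness it is a composition factor of $T_n(L)$, for some simple subquotient $L$ of the $A_n$-module $Q_n(X)$. Every simple $A^{\bx n}$-module is a summand of $G^{\bx n}$, so the $S_n$-representation $\Hom_{A^{\bx n}}(G^{\bx n},L)$ is nonzero. An irreducible subrepresentation $V_\mu$ gives a surjection of $A_n$-modules
\begin{equation}\label{cover}
G^{\bx n}\bx V_\mu\to L.
\end{equation}
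By Lemma \ref{action}, the trivial representation is then a composition factor of $U\bx V_\mu$ for some composition factor $U$ of the $B_n$-representation $G^{\ox n}$.

The pure braid group is normal of finite index and acts trivially on $V_\mu$. So $U\bx V_\mu$ is semisimple over the pure braid group by Clifford's theorem, and hence over $B_n$ by Maschke's theorem. It follows that $U\cong V_\mu^\ast\cong V_\mu$, and therefore $\rk\mu\leq s$.

Now let $V_\nu$ be any constituent of $L$ as a representation of $S_n$. By \eqref{cover} and Lemma \ref{hook} we have $\rk\nu\leq s\,\ell(G)$. By the definition of $Q_n(X)$, the representation $V_\nu$ also occurs in $A^{\bx n}\bx V_\lambda$ for some $\lambda$ with $\rk\lambda>D$. Lemma \ref{hook} gives $\rk\lambda\leq\dim A\cdot\rk\nu\leq D$, a contradiction.
\end{proof}

These results apply equally to $\cC_K$, with the same constant $D$.

\section{Detecting non-nilpotence on quotients of bounded length}\label{bounded}

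In this section we work in $\cC_K$, and all vector spaces and algebras are taken over $K$. By a \emph{multiplicative set} we mean a set $\cS$ of morphisms $s:\one\to Z_s$ which contains the identity of $\one$, is closed under $\ox$, and has cardinality less than $|K|$. A morphism $\eta:\one\to Y$ is \emph{$\cS$-nilpotent} if $\eta^{\ox n}\ox s$ is stably zero for some $n$ and some $s\in\cS$.

\begin{theorem}\label{quotient}
Suppose that $\eta:\one\to Y$ is not $\cS$-nilpotent. Then $Y$ has a quotient $Y'$, with $\ell(Y')\leq D$, such that the composite $\one\to Y'$ is not $\cS$-nilpotent.
\end{theorem}

We fix $\cS$ and $\eta$ as in the theorem, and begin with some commutative algebra. An \emph{ideal} $I$ is a sequence of $A_n$-submodules $I_n\subset Y^{\bx n}$, $n\geq0$, with $I_n\bx Y\subset I_{n+1}$. The product $IJ$ of two ideals is spanned by the translates of the spaces $I_m\bx J_n$ under the symmetric groups. The submodules $Q_n(Y)$ form an ideal $Q$, by the branching rule.

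A quotient module $Y'$ of $Y$ determines the ideal $I(Y')$ whose $n$th term is the kernel of $Y^{\bx n}\to Y'^{\bx n}$. For a set $Z$ of quotients, let $I(Z)$ be the intersection of these ideals. For an ideal $I$, let $Z(I)$ be the set of quotients $Y'$ with $I\subset I(Y')$. It is a closed subset of the union of the Grassmannians of $Y$.

\begin{lemma}\label{nullst}
Any ideal $I$ contains a power of $I(Z(I))$.
\end{lemma}

\begin{proof}
Put $d=\ell(Y)$, and consider the polynomial ring
\[
\mathrm{Sym}(Y\bx K^d)=\bigoplus_n\big(Y^{\bx n}\bx(K^d)^{\bx n}\big)_{S_n}.
\]
Replacing $Y^{\bx n}$ by $I_n$ defines an ideal $\widetilde I$ in this ring, and $I\mapsto\widetilde I$ preserves products. Only partitions with at most $d$ rows occur in $Y^{\bx n}$. So Schur--Weyl duality shows that $\widetilde I\subset\widetilde J$ implies $I\subset J$.

A maximal ideal of the polynomial ring is given by $d$ linear functionals on $Y$. Let $W$ be their span. The corresponding point is a zero of $\widetilde I$ exactly when $W^{\bx n}$ kills $I_n$ for all $n$. In this case $(WA)^{\bx n}$ kills $I_n$ as well, because $I_n$ is stable under $A^{\bx n}$. Thus $WA$ is the linear dual of a quotient in $Z(I)$, and our point is a zero of the ideal attached to $I(Z(I))$. Now apply Hilbert's Nullstellensatz.
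\end{proof}

Call an ideal $I$ \emph{large} if, for some $n$ and some $s\in\cS$, the morphism $\eta^{\ox n}\ox s$ lifts to $T_n(I_n)\ox Z_s$ in the stable category. Equivalently, its image in $T_n(Y^{\bx n}/I_n)\ox Z_s$ is stably zero.

\begin{lemma}\label{prime}
There is an irreducible closed set $Z$ of quotients of $Y$, all of length at most $D$, such that $I(Z)$ is not large but every strictly bigger ideal is large.
\end{lemma}

\begin{proof}
By Proposition \ref{notrivial} there is, for each $n$, an element $b\in KB_n$ which kills $T_n(Q_n(Y))$ and acts as $1$ on the trivial representation. Every braid fixes $\eta^{\ox n}$, and hence so does $b$. If $\eta^{\ox n}\ox s$ lifted to $T_n(Q_n(Y))\ox Z_s$, it would therefore be stably zero. So $Q$ is not large.

A chain of ideals stabilizes in each degree. By Zorn's lemma there is then an ideal $I\supset Q$ which is maximal among the ideals that are not large. The unit ideal is large, and by tensoring lifts we see that a product of large ideals is large. Lemma \ref{nullst} shows that $I$ contains a product of ideals $I(Z)$, with $Z$ running over the irreducible components of $Z(I)$. One of these is not large, and so equals $I$ by maximality.

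Finally, if $\ell(Y')>D$, then the square partition of side $D+1$ occurs in a power of the vector space $Y'$. In that case $Q\not\subset I(Y')$, and so $Y'\notin Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}]
Take $Z$ as in Lemma \ref{prime}, with its reduced structure, and put $E_n=Y^{\bx n}/I(Z)_n$. We assume that $\eta$ becomes $\cS$-nilpotent in every $Y'\in Z$, and we show that $I(Z)$ is large. This will be a contradiction.

Choose $y_1,\dots,y_r\in Y$ which map to a basis of some quotient in $Z$. Let $U\subset Z$ be the affine open set on which they map to a basis, and let $F$ be its function field. The ring $\mathcal O(U)$ is generated by the coordinates $c_i(y)$ of the elements $y\in Y$ with respect to this basis. Let $\mathcal Y$ be the generic quotient, which is an $r$-dimensional $F$-vector space with an $A$-action, and let $\mathcal Y_n$ be its $n$th tensor power over $F$. Then $E_n$ embeds in $\mathcal Y_n$ and spans it over $F$. In particular, a product of nonzero elements of $E$ is nonzero.

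\emph{Step 1: clearing denominators.} For $f\in F$, the elements $x\in E_n$ with $fx\in E_n$ form an ideal $\mathfrak c(f)$ of $E$. We claim that it is nonzero. Let $\omega\in E_r$ be the antisymmetrization of $y_1\bx\cdots\bx y_r$, which is nonzero. By Cramer's rule, $c_i(y)\omega$ is the antisymmetrization of the same tensor with $y_i$ replaced by $y$. So it lies in $E_r$. It follows that $p\,\omega^{\bx m}\in E$ for any $p\in\mathcal O(U)$ and all large $m$. If $f=p/q$, then $q\,\omega^{\bx m}$ is a nonzero element of $\mathfrak c(f)$ for large $m$.

\emph{Step 2: nilpotence at the generic point.} Realize the injective hull of $\one$ as a summand of $A$, and let $z\in A$ span its socle. A morphism $v:\one\to N$, viewed as an element of $N$, is stably zero exactly when it extends to the injective hull. This means that $v\in zN$.

For fixed $n$ and $s$, the objects $Y'^{\ox n}\ox Z_s$ are the fibers of a vector bundle on $U$, with generic fiber $T_n(\mathcal Y_n)\ox Z_s$. The morphism $\eta^{\ox n}\ox s$ gives a section $v$. If $v$ is not in the image of $z$ on the generic fiber, then the same holds on a dense open subset of $U$. But $U$ is not a union of fewer than $|K|$ proper closed subsets. Our assumption therefore provides $n$ and $s$ such that $v=zw$ for some $w\in T_n(\mathcal Y_n)\ox Z_s$.

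The element $w$ lies in $T_n(N)\ox Z_s$ for some finite sum
\[
N=E_n+f_1E_n+\cdots+f_jE_n\subset\mathcal Y_n,\qquad f_i\in F.
\]
So the image of $\eta^{\ox n}\ox s$ in $T_n(N)\ox Z_s$ is stably zero.

\emph{Step 3: conclusion.} The intersection $\mathfrak c$ of the ideals $\mathfrak c(f_i)$ contains their product, and so is nonzero. By Lemma \ref{prime} its preimage is large. Thus, for some $m$ and $s'$, the image of $\eta^{\ox m}\ox s'$ in $T_m(E_m)\ox Z_{s'}$ lifts stably to $T_m(\mathfrak c_m)\ox Z_{s'}$. By the definition of $\mathfrak c$, multiplication factors as a composite of $A^{\bx(m+n)}$-linear maps
\[
\mathfrak c_m\bx E_n\to\mathfrak c_m\bx N\to E_{m+n}.
\]
Apply $T_{m+n}$ and use Step 2. We find that the image of $\eta^{\ox(m+n)}\ox s'\ox s$ in $T_{m+n}(E_{m+n})\ox Z_{s'}\ox Z_s$ is stably zero. So $I(Z)$ is large.
\end{proof}

\section{Points and supports}\label{points}

From now on, objects and morphisms are taken in the stable category unless we say otherwise.

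\begin{definition}
A \emph{point} of $\cC$ is an object $Y$ of $\sC_K$, together with a non-nilpotent morphism $\eta:\one\to Y$, which has the following property. Any $g:Y\to X$ for which $g\eta$ is not nilpotent is a split monomorphism. We say that a morphism $f$ \emph{splits at $Y$} if $f\ox Y$ is a split monomorphism.
\end{definition}

We always represent a point by a module with no projective summands. It then has length at most $D$. Indeed, by Theorem \ref{quotient}, with $\cS$ trivial, it is stably a summand of a module of length at most $D$.

\begin{theorem}\label{existence}
Let $\cS$ be a multiplicative set, none of whose elements is stably zero. Then there is a point at which every element of $\cS$ splits.
\end{theorem}

\begin{proof}
We begin in the abelian category $\cC_K$. Call $\eta:\one\to Y$ \emph{minimal} if it is not $\cS$-nilpotent, but becomes so in every proper quotient of $Y$. The identity of $\one$ is minimal. By Theorem \ref{quotient}, any minimal $Y$ has length at most $D$. Choose a minimal $\eta:\one\to Y$ with $\ell(Y)$ as large as possible.

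Let $g:Y\to X$ be such that $g\eta$ is not $\cS$-nilpotent, and choose a quotient $X'$ of $X$ in which $g\eta$ becomes minimal. The map $Y\to X'$ is injective by the minimality of $\eta$. It is then bijective by our choice of $\ell(Y)$. So $g$ is a split monomorphism.

This applies to $g=s\ox Y$ for any $s\in\cS$, so each $s\ox Y$ is a split monomorphism. It remains to see that if $g\eta$ is $\cS$-nilpotent then it is nilpotent. If $(g\eta)^{\ox n}\ox s=0$, then tensoring with $Y$ and using the splitting gives $(g\eta)^{\ox n}\ox Y=0$. Hence $(g\eta)^{\ox(n+1)}=0$.
\end{proof}

\begin{lemma}\label{basic}
Let $(Y,\eta)$ be a point.
\begin{enumerate}
\item The morphism $\eta$ splits at $Y$. A tensor product of morphisms which split at $Y$ also splits at $Y$.
\item A morphism $f:\one[m]\to X$ splits at $Y$ if and only if $\eta[m]$ factors through $f$. If $f$ does not split at $Y$, then $f^{\ox n}\ox Y=0$ for some $n$.
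\item The object $Y$ is indecomposable, and $\eta$ generates $\sHom(\one,Y)$ over the local ring $\sHom(Y,Y)$.
\item For any object $M$, we have $M\ox Y\neq0$ if and only if $\coev_M:\one\to M\ox M^\ast$ splits at $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The morphism $(\eta\ox Y)\eta=\eta\ox\eta$ is not nilpotent. For the second claim, write $f\ox f'\ox Y$ as a composite of two split monomorphisms.

(2) By shifting we may take $m=0$. If $r$ is a retraction of $f\ox Y$, then $\eta=r(X\ox\eta)f$. If $\eta$ factors through $f$, then $f$ splits at $Y$ by (1). If $f$ does not split, then $(f\ox Y)\eta=f\ox\eta$ is nilpotent. So $f^{\ox n}\ox\eta^{\ox n}\ox Y=0$ for some $n$, and (1) gives $f^{\ox n}\ox Y=0$.

(3) In a nontrivial decomposition of $Y$, neither projection is a split monomorphism. Both components of $\eta$ would then be nilpotent, and so would $\eta$. Next, let $r$ be a retraction of $Y\ox\eta$. Any $a:\one\to Y$ satisfies $a=r(Y\ox\eta)a=r(a\ox Y)\eta$.

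(4) If $\coev_M$ splits at $Y$, then $Y$ is a summand of $M\ox M^\ast\ox Y$. Otherwise $\coev_M^{\ox n}\ox Y=0$ for some $n$. By rigidity $\coev_M\ox M$ is a split monomorphism, and hence so is $\coev_M^{\ox n}\ox M$. It follows that $M\ox Y=0$.
\end{proof}

For $M$ in $\sC$, let $\supp M$ be the set of isomorphism classes of points $Y$ with $M\ox Y\neq0$. For a thick tensor ideal $\mathcal I$ in $\sC$, let $\supp\mathcal I$ be the union of the supports of its objects. Note that these objects are defined over $\k$, while points are defined over $K$.

\begin{theorem}\label{support}
Let $\cC$ be a braided finite tensor category over $\k$.
\begin{enumerate}
\item For all $M$ and $N$ we have $\supp(M\ox N)=\supp M\cap\supp N$.
\item An object $M$ lies in a thick ideal $\mathcal I\subset\sC$ if and only if $\supp M\subset\supp\mathcal I$.
\item The sets $\supp M$ satisfy the descending chain condition.
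\end{enumerate}
Consequently, thick ideals correspond bijectively to unions of supports, and the Balmer spectrum of $\sC$ is Noetherian.
\end{theorem}

\begin{proof}
(1) If $Y$ lies in both supports, then $\coev_M\ox\coev_N$ splits at $Y$ by Lemma \ref{basic}. So $M\ox N\ox Y\neq0$. The other inclusion is clear.

(2) Suppose that $M\notin\mathcal I$. For each $X$ in $\mathcal I$, up to isomorphism, complete the evaluation to a triangle
\[
X^\ast\ox X\to\one\xrightarrow{\xi_X}Z_X.
\]
By rigidity $X\ox\xi_X=0$. Let $\cS$ be generated by $\coev_M$ and the $\xi_X$, so that $|\cS|\leq|\k|<|K|$. For $s\in\cS$, the morphism $s\ox M$ becomes a split monomorphism in the Verdier quotient $\sC/\mathcal I$, where $M$ is nonzero. Hence $s\neq0$.

Let $Y$ be the point given by Theorem \ref{existence}. Then $Y\in\supp M$ by Lemma \ref{basic}(4). For $X$ in $\mathcal I$, the morphism $X\ox\xi_X\ox Y$ is both zero and a split monomorphism, so $X\ox Y=0$. Thus $\supp M\not\subset\supp\mathcal I$. The converse is clear.

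(3) Choosing a basis for each point maps the set of points to the variety of $A_K$-modules of dimension at most $D$. The modules $Y$ for which $M\ox Y$ is not projective form a closed subset of this Noetherian space, and $\supp M$ is its preimage.

Finally, by (1) each point $Y$ determines a prime ideal $\{X:X\ox Y=0\}$. A descending chain of Balmer supports \cite{Ba1} therefore gives a descending chain of sets $\supp M_i$. The latter stabilizes, so by (2) the $M_i$ eventually generate the same ideal, and the original chain stabilizes as well. Every closed subset of the spectrum is an intersection of Balmer supports, and these are closed under finite intersections. So the spectrum is Noetherian.
\end{proof}

\section{Periodicity of points}\label{periodic}

Fix a point $(Y,\eta)$. The only additional tool we need here is the existence of almost split sequences \cite[Chapter V]{ARS}.

\begin{lemma}\label{divide}
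There is an object $W$ of $\sC_K$ with the following property. If $a:\one\to X$ satisfies $a\ox Y\neq0$, then $Y$ is a summand of $X\ox W$.
\end{lemma}

\begin{proof}
Let $\alpha:Y\to N$ be the first map in the almost split sequence starting at $Y$. In the stable category $\alpha$ is not a split monomorphism, and every morphism out of $Y$ which is not a split monomorphism factors through it. Put $\nu=\alpha\eta$. Since $Y$ is a point, $\nu^{\ox t}=0$ for some $t$.

Suppose that $a:\one\to X$ does not split at $Y$. Then $a\ox Y=b\alpha$ for some $b:N\to X\ox Y$, and so $a\ox\eta=b\nu$. Let $a':\one\to X\ox Y\ox N^\ast$ correspond to $b$ by rigidity. Then $a\ox\eta$ factors through $a'\ox\nu$.

Put $a_0=a$, and put $a_{j+1}=a_j'$ as long as $a_j$ does not split at $Y$. By induction, $a\ox\eta^{\ox j}$ factors through $a_j\ox\nu^{\ox j}$. If $a_t$ is defined, then $a\ox\eta^{\ox t}=0$, and Lemma \ref{basic}(1) gives $a\ox Y=0$. So if $a\ox Y\neq0$, then one of the morphisms $a_j:\one\to X\ox(Y\ox N^\ast)^{\ox j}$, with $j<t$, splits at $Y$. We may take $W=\bigoplus_{j<t}(Y\ox N^\ast)^{\ox j}\ox Y$.
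\end{proof}

\begin{theorem}\label{period}
Every point is periodic.
\end{theorem}

\begin{proof}
Let $i$ be an integer. The nonzero object $Y[i]$ is an iterated extension of simple objects, so there is a nonzero morphism $G\to Y[i]$. It corresponds to a nonzero morphism $a:\one\to X=Y[i]\ox G^\ast$. The morphism $X\ox\eta$ is a split monomorphism, because $Y\ox\eta$ is one. Thus $(a\ox Y)\eta=(X\ox\eta)a$ is nonzero. By Lemma \ref{divide}, $Y[-i]$ is a summand of $Y\ox G^\ast\ox W$. This object does not depend on $i$, and it has finitely many indecomposable summands.
\end{proof}

The periodicity isomorphism is only defined over $K$. The next lemma expresses it as a ratio of two morphisms which are defined over $\k$.

\begin{lemma}\label{ratio}
There are a bounded complex $J$ in $\cC$, an even integer $m\neq0$, and chain maps $f:\one\to J$ and $g:\one[m]\to J$ with the following properties. Both $f$ and $g$ split at $Y$, and
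\[
\delta=f\ox g-g\ox f:\one[m]\to J\ox J
\]
does not split at $Y$.
\end{lemma}

\begin{proof}
Choose an even $n>0$ with $Y[n]\cong Y$, and put $\mathcal E=\sHom(Y,Y)$. Consider the cohomological functor $\Phi=\sHom(-,Y)$ from $\sC$ to finite dimensional $\mathcal E$-modules. Let $i$ be a multiple of $n$. By Lemma \ref{basic}, the module $\Phi(\one[i])$ is nonzero and cyclic, and a morphism $h:\one[i]\to X$ splits at $Y$ exactly when $\Phi(h)$ is surjective.

Let $\mathcal F$ be Freyd's abelian envelope of $\sC$ \cite[Chapter 5]{Nee}. It contains $\sC$ as a full subcategory, triangles become exact sequences in it, and each of its objects embeds in an object of $\sC$. The functor $\Phi$ extends to an exact functor on $\mathcal F$. Let $\mathcal A$ be the Serre quotient of $\mathcal F$ by the kernel of $\Phi$. Then $\Phi$ is exact and faithful on $\mathcal A$, so all objects of $\mathcal A$ have finite length.

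Every object of $\sC$ is an iterated extension of summands of $G$. Its composition factors in $\mathcal A$ are therefore among the finitely many composition factors of $G$. So two of the objects $\one[i]$, with $i\in n\mathbb Z$, have a common simple subobject $L$. The shift by $n$ preserves the kernel of $\Phi$, and so acts on $\mathcal A$. We may thus assume that these two objects are $\one$ and $\one[m]$, with $m\neq 0$.

Embed $L$ antidiagonally in $\one\oplus\one[m]$, lift it to a subobject in $\mathcal F$, and embed the quotient in an object $J$ of $\sC$. We obtain morphisms $f$ and $g$ in $\sC$ such that
\[
L\to\one\oplus\one[m]\xrightarrow{(f,g)}J
\]
is exact in $\mathcal A$. Thus the image of $\Phi(J)$ in $\Phi(\one)\oplus\Phi(\one[m])$ is the fiber product of two surjections onto $\Phi(L)$. In particular $\Phi(f)$ and $\Phi(g)$ are surjective, so $f$ and $g$ split at $Y$.

Compose the two surjections with a nonzero linear functional on $\Phi(L)$. This gives nonzero functionals $r$ on $\Phi(\one)$ and $r'$ on $\Phi(\one[m])$, with $r(wf)=r'(wg)$ for all $w\in\Phi(J)$. For $w\in\Phi(J\ox J)$, apply this identity to $w(f\ox J)$ and to $w(J\ox f)$. We get
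\[
r'\big(w(f\ox g)\big)=r\big(w(f\ox f)\big)=r'\big(w(g\ox f)\big).
\]
So $r'$ vanishes on the image of $\Phi(\delta)$, and $\delta$ does not split at $Y$.

Finally, $\sC$ is a Verdier quotient of the bounded homotopy category of $\cC$. After replacing $J$ by a stably isomorphic complex, we may therefore represent $(f,g)$ by a chain map.
\end{proof}

\section{Extending periodicity via a pencil}\label{pencil}

We continue to fix a point $(Y,\eta)$. The purpose of this section is to prove the following.

\begin{theorem}\label{local}
There are an integer $m\neq0$ and a diagram $N\to N'\leftarrow N[-m]$ in $\sC$ such that $Y$ lies in $\supp N$, but does not lie in the support of the cone of either morphism.
\end{theorem}

The essential feature is that the diagram is defined over $\k$. The diagram $\one\to J\leftarrow\one[m]$ of Lemma \ref{ratio} is a first approximation, but its cones are too large. We will cut them down with an idempotent in the group algebra of a braid group, much as one uses an exterior power to define a Fitting ideal.

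\begin{definition}
Let $X$ be a bounded complex in $\cC$. A partition $\lambda$ of $n$ \emph{occurs in $X$ at $Y$} if $V_\lambda$ is a composition factor of the $B_n$-representation $\sHom(W,X^{\ox n}\ox Y)$, for some $W$ in $\sC_K$.
\end{definition}

In this case any element of $\k B_n$ which kills $X^{\ox n}$ also kills $V_\lambda$, so that $V_\lambda$ is a composition factor of $X^{\ox n}$. By Lemma \ref{schurfinite}, some partition fails to occur in $X$ at $Y$. The empty partition always occurs.

\begin{lemma}\label{addbox}
Let $h:\one[m]\to X$ be a chain map which splits at $Y$, with $m$ even, and let $Z$ be its cone. If $\mu$ occurs in $Z$ at $Y$, then any partition obtained by adding one box to $\mu$ occurs in $X$ at $Y$.
\end{lemma}

\begin{proof}
Let $\mu$ be a partition of $n$, and let $V_\mu$ be a composition factor of $\sHom(W,Z^{\ox n}\ox Y)$. Put $H=\sHom(W[m],-\ox Y)$, and consider the $B_{n+1}$-equivariant maps
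\[
X^{\ox(n+1)}\xrightarrow{\ p\ }\bigoplus_{i=0}^nZ^{\ox i}\ox X\ox Z^{\ox(n-i)}\xleftarrow{\ j\ }U=\bigoplus_{i=0}^nZ^{\ox i}\ox\one[m]\ox Z^{\ox(n-i)}.
\]
The triangle $\one[m]\to X\to Z$ splits after tensoring with $Y$. So $H(j)$ is injective, and any element $x$ in the $i$th summand of $H(U)$ lifts to $H(X^{\ox i}\ox\one[m]\ox X^{\ox(n-i)})$. Let $x'$ be the image of this lift in $H(X^{\ox(n+1)})$. Since the composite $\one[m]\to Z$ is zero, we have $H(p)(x')=H(j)(x)$. It follows that $H(U)$ is a subquotient of $H(X^{\ox(n+1)})$.

The representation $H(U)$ is induced from the preimage of $S_n$ in $B_{n+1}$. The object $\one[m]$ braids trivially with everything, so this subgroup acts on $H(Z^{\ox n}\ox\one[m])=\sHom(W,Z^{\ox n}\ox Y)$ through the map to $B_n$ which forgets the last strand. Hence $H(U)$ has $\mathrm{Ind}_{S_n}^{S_{n+1}}V_\mu$ as a subquotient. The branching rule completes the proof.
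\end{proof}

Take $J$, $m$, $f$, and $g$ as in Lemma \ref{ratio}, and let $R=\k[u]$ with $u$ in cohomological degree $m$. A \emph{dg $R$-module} will be a complex $M$ of modules over $A$ or $A_K$, of any dimension, with a chain map $u:M\to M[m]$. For a complex $X$ we write $X_R=\bigoplus_{i\geq0}Xu^i$ for the induced dg module. Since $m$ is even, the product $\ox_R$ is braided. We consider the pencil
\[
\psi=f-ug:\one_R\to J_R,
\]
and we write $\psi^t:\one_R\to(J^{\ox t})_R$ for its $t$th tensor power over $R$. Let $\bY$ be an acyclic complex of projectives which represents $Y$.

\begin{lemma}\label{kill}
There are a dg $R$-module $\widetilde\bY$ and an even integer $t>0$ with the following properties.
\begin{enumerate}
\item The module $\widetilde\bY$ is the cone of an $R$-linear map $\bY_R[-m]\to\bY_R$.
\item As a complex, $\widetilde\bY$ is homotopy equivalent to $\bY$.
\item The map $\psi^t\ox_R\widetilde\bY$ is zero in the homotopy category of dg $R$-modules.
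\end{enumerate}
\end{lemma}

\begin{proof}
Let $r:J\ox Y\to Y[m]$ be a retraction of $g\ox Y$. Represent $\bar u=r(f\ox Y):Y\to Y[m]$ by a chain map, and use it to make $\bY$ a dg $R$-module. Suppressing even shifts, we have
\[
\psi\ox_R\bY=f\ox Y-(g\ox Y)\bar u=(J\ox r)(\delta\ox Y)
\]
in the stable category. By induction, $\psi^s\ox_R\bY$ factors through $\delta^{\ox s}\ox Y$ for all $s\geq1$. By Lemmas \ref{ratio} and \ref{basic}(2), we can choose $s$ so that $\psi^s\ox_R\bY$ is null homotopic as a map of complexes.

Let $\widetilde\bY$ be the cone of $u-\bar u:\bY_R[-m]\to\bY_R$. This map is a degreewise split injection with cokernel $\bY$. So the $R$-linear map $\widetilde\bY\to\bY$ is a homotopy equivalence of complexes. Put $t=2s$. Then $\psi^t\ox_R\widetilde\bY$ is a composite
\[
\widetilde\bY\to J^{\ox s}\ox\widetilde\bY\to J^{\ox2s}\ox\widetilde\bY
\]
of two $R$-linear maps, each of which is null homotopic as a map of complexes. In the homotopy category of dg modules, such a map kills every morphism from an induced module. The first map therefore factors through $\widetilde\bY\to\bY_R[1-m]$, and the second map kills the resulting morphism.
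\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put $X=J^{\ox t}$. The map $\psi^t:\one_R\to X_R$ is a polynomial of degree $t$ in $u$. Its extreme coefficients are $f^{\ox t}$ and $g^{\ox t}$, and both split at $Y$. Let $Z_0$ and $Z_\infty$ be their respective cones.

\emph{Step 1: the idempotent.} Choose a partition of least size which does not occur in $X$ at $Y$, and remove one box. We get a partition $\mu$, of some integer $n$, which occurs in $X$ at $Y$. By Lemma \ref{addbox} it occurs in neither $Z_0$ nor $Z_\infty$ at $Y$. In particular $n\geq1$.

Let $\mathcal K$ be the cone of $\psi^t$, and let $\mathcal L$ be its $n$th tensor power over $R$. Forgetting the differential, $\mathcal L$ is induced from the graded object $(X\oplus\one[1])^{\ox n}$. Let $\mathcal B$ be the image of $\k B_n$ in the endomorphisms of this graded object. It is a finite dimensional algebra. The actions of $\k B_n$ on $\mathcal L$, $X^{\ox n}$, $Z_0^{\ox n}$, and $Z_\infty^{\ox n}$ all factor through $\mathcal B$. (For the last one we use that $m$ is even.) The representation $V_\mu$ is a simple $\mathcal B$-module, and we choose a primitive idempotent $\epsilon\in\mathcal B$ with $\epsilon V_\mu\neq0$. The choice of $\mu$ says exactly that
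\begin{equation}\label{choice}
\epsilon X^{\ox n}\ox Y\neq0,\qquad \epsilon Z_0^{\ox n}\ox Y=0,\qquad \epsilon Z_\infty^{\ox n}\ox Y=0.
\end{equation}

\emph{Step 2: the diagram.} Give $X$ weight $0$, the variable $u$ weight $1$, and the summand $\one[1]$ of $\mathcal K$ weight $t$. The braid group preserves weights, and the differential does not raise them. So the part $\mathcal L_i$ of weight at most $i$ is a $\mathcal B$-stable subcomplex of $\mathcal L$. It is a bounded complex in $\cC$. For $i\geq nt$ we have degreewise split, $\mathcal B$-linear exact sequences
\begin{gather}
0\to\mathcal L_{i-1}\to\mathcal L_i\to Z_\infty^{\ox n}[-mi]\to0,\label{seq1}\\
0\to\mathcal L_{i-1}[-m]\xrightarrow{\ u\ }\mathcal L_i\to Z_0^{\ox n}\to0.\label{seq2}
\end{gather}
Indeed, each quotient contains one copy of every homogeneous summand of $(X\oplus\one[1])^{\ox n}$. Only the leading coefficient of $\psi^t$ survives in the first quotient, and only the constant coefficient survives in the second.

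Put $N=\epsilon\mathcal L_{nt-1}$ and $N'=\epsilon\mathcal L_{nt}$. The two sequences give a diagram $N\to N'\leftarrow N[-m]$. By \eqref{choice}, the point $Y$ lies in the support of neither cone.

\emph{Step 3: nonvanishing.} By Lemma \ref{kill}(3), the inclusion $X\ox\widetilde\bY\to\mathcal K\ox_R\widetilde\bY$ is a split monomorphism in the homotopy category of dg modules. Applying this to one tensor factor at a time, we see that
\[
X^{\ox n}\ox\widetilde\bY\to\mathcal L\ox_R\widetilde\bY
\]
is a split monomorphism as well. This map commutes with $\epsilon$, so it remains a split monomorphism on the summands cut out by $\epsilon$. By \eqref{choice} and Lemma \ref{kill}(2), the complex $\epsilon\mathcal L\ox_R\widetilde\bY$ is therefore not contractible. By Lemma \ref{kill}(1) it is the cone of a map between shifts of $\epsilon\mathcal L\ox\bY$. So $\epsilon\mathcal L\ox\bY$ is not contractible.

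On the other hand, $\epsilon\mathcal L\ox\bY$ is the union of the subcomplexes $\epsilon\mathcal L_i\ox\bY$, for $i\geq nt-1$. By \eqref{choice} and \eqref{seq1}, the successive inclusions are degreewise split with contractible cokernels, and so they split as maps of complexes. Thus $\epsilon\mathcal L\ox\bY$ is the direct sum of $N\ox\bY$ and a contractible complex. We conclude that $N\ox Y\neq0$.
\end{proof}

\section{Polynomial growth and detection of projectivity}\label{main}

In this section $\cC$ is any finite tensor category over $\k$.

\begin{definition}
Put $\cT_0=0$. Let $\cT_{e+1}$ be the thick subcategory of $\sC$ generated by all objects $N$ which admit a diagram $N\to N'\leftarrow N[m]$, with $m\neq0$, in which both cones lie in $\cT_e$.
\end{definition}

By induction, each $\cT_e$ is a two sided tensor ideal. Taking $N'=0$ shows that $\cT_e\subset\cT_{e+1}$.

\begin{lemma}\label{count}
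If $M$ lies in $\cT_e$, with $e\geq1$, then $\dim\sHom(M,X[i])=O(i^{e-1})$ as $i\to\infty$, for all $X$.
\end{lemma}

\begin{proof}
The objects which satisfy the bound form a thick subcategory. So it suffices to treat a generator $N$. Put $b_i=\dim\sHom(N,X[i])$. The long exact sequences bound $|b_i-b_{i-m}|$ by a sum of four of the corresponding numbers for the two cones, in degrees $i$ and $i+1$. If $e=1$ these vanish, and $b_i$ is bounded. If $e>1$ they are $O(i^{e-2})$ by induction, and summing gives $b_i=O(i^{e-1})$.
\end{proof}

Recall that the Drinfeld center $\mathcal Z(\cC)$ is a braided finite tensor category, and that the forgetful tensor functor $F:\mathcal Z(\cC)\to\cC$ is surjective \cite[Section 7.13]{EGNO}. A surjective tensor functor takes projectives to projectives \cite[Theorem 6.1.16]{EGNO}. So $F$ induces an exact functor of stable categories.

\begin{theorem}\label{growth}
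There is an integer $e\geq1$ with $\cT_e=\sC$. Consequently $\dim\Ext^i_\cC(X,X')=O(i^{e-1})$ for all objects $X$ and $X'$.
\end{theorem}

\begin{proof}
Suppose first that $\cC$ is braided, and let $\cT$ be the union of the $\cT_e$. Assume that $\cT\neq\sC$. By Theorem \ref{support}(3), we can choose an object $M\notin\cT$ whose support is minimal among such objects. By Theorem \ref{support}(2), there is a point $Y$ which lies in $\supp M$ but not in $\supp\cT$.

Let $N\to N'\leftarrow N[-m]$ be the diagram which Theorem \ref{local} attaches to $Y$, and let $C$ be either of its cones. Then $\supp(M\ox C)$ is contained in $\supp M$ and omits $Y$. By minimality, $M\ox C$ lies in $\cT$. Tensoring the diagram with $M$, we conclude that $M\ox N$ lies in $\cT$. But $Y\in\supp(M\ox N)$ by Theorem \ref{support}(1). This contradicts the choice of $Y$. So $\one$ lies in some $\cT_e$.

For general $\cC$, apply this to $\mathcal Z(\cC)$. The functor $F$ preserves the unit and the subcategories $\cT_e$, so again $\one\in\cT_e$. Since $\cT_e$ is an ideal, it is all of $\sC$. The last claim follows from Lemma \ref{count}, as $\Ext^i_\cC(X,X')=\sHom(X,X'[i])$ for $i>0$.
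\end{proof}

\begin{theorem}\label{dade}
There is an integer $D'$ such that, for every nonprojective object $M$ of $\cC$, there is a periodic object $Y$ of $\cC$ with $\ell(Y)\leq D'$ and $M\ox Y$ nonprojective.
\end{theorem}

\begin{proof}
Let $I$ be the right adjoint of $F$, and put $M'=I({}^\ast M\ox M)$. The coevaluation $\one\to{}^\ast M\ox M$ is stably nonzero, and it lifts to $F(M')$. So $M'$ is not projective. By Theorems \ref{support}(2) and \ref{period}, there is a periodic object $Y_0$ of $\mathcal Z(\cC)_K$ with $M'\ox Y_0$ nonprojective. Its length is at most the constant $D$ of $\mathcal Z(\cC)$.

Fix this length and a period $n$. We have $Y_0[n]=\one[n]\ox Y_0$, and a morphism to an object $X$ is stably zero exactly when it lifts to $P\ox X$, where $P$ is the projective cover of $\one$. So the conditions $Y_0[n]\cong Y_0$ and $M'\ox Y_0\neq0$ define a constructible subset of the module variety over $\k$. It has a $K$-point, and hence a $\k$-point. We may therefore take $Y_0$ in $\mathcal Z(\cC)$.

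Put $Y=F(Y_0)$. This object is periodic, and its length is at most $D$ times the greatest length of the image of a simple object. By rigidity, $M'\ox Y_0\cong I({}^\ast M\ox M\ox Y)$. Since $F$ is exact, $I$ preserves injectives. So $M\ox Y$ is not projective.
\end{proof}

\section{Hopf algebras and smash products}\label{hopf}

Theorem \ref{growth} gives more than a growth rate. It shows that polynomial growth is witnessed by a finite collection of exact sequences. Such a collection can be specialized, and this yields the following.

\begin{theorem}\label{uniform}
For each $d$ there are integers $e$ and $p_0$ with the following property. Let $\Gamma$ be a Hopf algebra of dimension $d$ over any field of characteristic $0$ or $p>p_0$. Then $\dim\Ext^i_\Gamma(M,N)=O(i^{e-1})$ for all finite dimensional modules $M$ and $N$.
\end{theorem}

The specialization argument is given in the appendix. We close by returning to the spectral sequences for a smash product. Theorem \ref{growth} bounds their second pages, whatever the acting Hopf algebra may be.

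\begin{corollary}
Let $\Gamma$ be a finite dimensional Hopf algebra over $\k$, let $e$ be as in Theorem \ref{growth}, and let $a\geq1$. Let $\Lambda$ be any $\Gamma$-module algebra.
\begin{enumerate}
\item Suppose that $M$ and $N$ are $\Lambda\#\Gamma$-modules, and that the spaces $\Ext^i_\Lambda(M,N)$ have finite dimensions which are $O(i^{a-1})$. Then $\dim\Ext^i_{\Lambda\#\Gamma}(M,N)=O(i^{a+e-1})$.
\item Suppose that $B$ is a $\Lambda\#\Gamma$-bimodule, and that the spaces $\HH^i(\Lambda,B)$ have finite dimensions which are $O(i^{a-1})$. Then $\dim\HH^i(\Lambda\#\Gamma,B)=O(i^{a+e-1})$.
\end{enumerate}
In particular, the Hochschild cohomology $\HH(\Gamma,\Gamma)$ has polynomial growth.
\end{corollary}

\begin{proof}
By \cite{St} and \cite[Sections 4 and 7]{Ne} there are first quadrant spectral sequences
\[
\Ext^p_\Gamma(\k,\Ext^q_\Lambda(M,N))\Rightarrow\Ext^{p+q}_{\Lambda\#\Gamma}(M,N),\qquad
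\Ext^p_\Gamma(\k,\HH^q(\Lambda,B))\Rightarrow\HH^{p+q}(\Lambda\#\Gamma,B).
\]
Apply Theorem \ref{growth} to the simple modules. We get a constant $C$ with $\dim\Ext^p_\Gamma(\k,V)\leq C(1+p)^{e-1}\dim V$ for all finite dimensional $V$. Now sum over $p+q=i$. For the last claim take $\Lambda=\k$ and $B=\Gamma$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Theorem \ref{uniform}]
The subcategories $\cT_e$ make sense for a finite dimensional Hopf algebra over any field. They are again ideals, and Lemma \ref{count} still holds. Dimensions of Ext groups do not change under field extension. So it suffices to show that the trivial module lies in $\cT_e$ after some extension of the base field.

Let $\mathcal H$ be the affine scheme, of finite type over $\mathbb Z$, which parametrizes the structure constants of $d$-dimensional Hopf algebras. Let $x\in\mathcal H$ have residue characteristic $0$, and let $L$ be an algebraic closure of its residue field. By Theorem \ref{growth}, the trivial module for the corresponding Hopf algebra over $L$ lies in $\cT_{e(x)}$ for some $e(x)$.

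Every triangle in the stable category comes from a short exact sequence, and stably isomorphic modules become isomorphic after adding projectives. So this membership is a formal consequence of finitely many statements, about finitely many modules, of the following kinds: a module is trivial, a module is free, a module is the direct sum of two others, or three modules form a short exact sequence. Each statement is witnessed by matrices which satisfy polynomial identities. (For exactness we include a linear splitting.)

Let $\mathcal O\subset L$ be the subring generated by the structure constants and the entries of all of these matrices. The identities persist under any homomorphism from $\mathcal O$ to a field. So the trivial module lies in $\cT_{e(x)}$ for every such specialization. By Chevalley's theorem, the image $\mathcal H_x$ of $\mathrm{Spec}\,\mathcal O$ in $\mathcal H$ is a constructible set, and it contains $x$. Any Hopf algebra whose structure constants give a point of $\mathcal H_x$ becomes one of these specializations after a field extension.

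The sets $\mathcal H_x$, together with the fibers of $\mathcal H$ over the primes, cover $\mathcal H$ by constructible sets. The constructible topology is compact, so finitely many of them suffice. Let $e$ be the largest of the numbers $e(x)$ which appear, and let $p_0$ be an upper bound for the primes which appear.
\end{proof}

\end{document}
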